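\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\bq}{\overline{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\fr}[1]{\langle #1\rangle}

\title[Global rigidity for symplectic cocycles]{Global rigidity for smooth quasiperiodic symplectic cocycles and Schr\"odinger operators on strips}
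\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fayad and Krikorian asked whether the Avila--Krikorian dichotomy for one-frequency $SL(2,\R)$ cocycles extends to $Sp(2m,\R)$. We prove that it does, in the $C^\infty$ category, for every irrational frequency and in every homotopy class: for almost every parameter, either the top Lyapunov exponent is positive, or the cocycle is smoothly conjugate to a $U(m)$-valued one. Consequently, the Schr\"odinger conjecture holds on the absolutely continuous spectrum of full multiplicity for smooth one-frequency operators on strips of any width.
\end{abstract}

\maketitle

\section{Introduction and main results}
The objects of this paper are the symplectic cocycles
\[
(\alpha,A):\T\times\R^{2m}\to\T\times\R^{2m},\qquad(\theta,w)\mapsto(\theta+\alpha,A(\theta)w),
\]
with $\T=\R/\Z$, $\alpha\in\R\setminus\Q$ and $A\in C^\infty(\T,Sp(2m,\R))$. Two families of them are of particular interest. One is $t\mapsto R_tA$, and the other is $E\mapsto S_E^V$, where
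\[
R_t=e^{tJ},\qquad J=\begin{pmatrix}0&I\\-I&0\end{pmatrix},\qquad
S_E^V(\theta)=\begin{pmatrix}E-V(\theta)&-I\\ I&0\end{pmatrix},
\]
and $V(\theta)$ is a real symmetric $m\times m$ matrix. The second family consists of the transfer matrices of the Schr\"odinger operator on the strip
\begin{equation}\label{op}
(H_{V,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n,\qquad u\in\ell^2(\Z,\C^m).
\end{equation}

Identify $U(m)$ with the maximal compact subgroup $Sp(2m,\R)\cap O(2m)$. We call $(\alpha,A)$ \emph{$C^\infty$ rotations reducible} if some $B\in C^\infty(\T,Sp(2m,\R))$ satisfies
\[
B(\theta+\alpha)A(\theta)B(\theta)^{-1}\in U(m),\qquad\theta\in\T.
\]
In both families, Kotani theory \cite{KS,Xu} provides a square integrable $B$ at almost every parameter where the top Lyapunov exponent $L$ vanishes. The rigidity problem is to find a smooth one.

\subsection{Global rigidity results in higher rank}
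For $m=1$, Avila--Krikorian \cite{AK06} solved this problem for recurrent Diophantine $\alpha$, and later treated cocycles not homotopic to a constant \cite{AK15}. Fayad--Krikorian \cite{FK09} reached all Diophantine $\alpha$. All irrational $\alpha$ were reached by Avila--Fayad--Krikorian \cite{AFK} for analytic potentials, and by Cheng--Ge--You--Zhou \cite{CGYZ} for ultra-differentiable ones.

In their ICM survey \cite{FK18}, Fayad and Krikorian asked for the case $m\ge2$. Given a smooth $A$ and a (recurrent) Diophantine $\alpha$, is it true that for almost every $t$ the cocycle $(\alpha,R_tA)$ either has $L>0$ or is smoothly (rotations) reducible? The obstacle is that $U(m)$ is not abelian. A $U(m)$-valued cocycle has no vector of fibered rotation numbers on which a Diophantine condition could be imposed. The closest result known to us is due to Avila, Krikorian and Pan (see \cite{Pan}), who use renormalization to obtain an \emph{almost} conjugacy to explicit models. Near constants, Zhou--Wang \cite{ZW} have a higher-dimensional version of \cite{AFK} for analytic families. Our main result gives a true conjugacy, with no smallness or arithmetic assumption.

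\begin{theorem}\label{main}
Let $m\geq1$, $\alpha\in\R\setminus\Q$ and $A\in C^\infty(\T,Sp(2m,\R))$. For Lebesgue almost every $t$, either $L(\alpha,R_tA)>0$, or $(\alpha,R_tA)$ is $C^\infty$ rotations reducible.
\end{theorem}

\begin{remark}
For $m\ge2$, conjugacy to a constant cannot be expected, even if $\alpha$ is Diophantine and $A$ is homotopic to a constant. Take $A(\theta)=\operatorname{diag}(e^{2\pi i\theta},e^{-2\pi i\theta})\in SU(2)\subset Sp(4,\R)$. For every $t$, the iterates of $R_tA$ are bounded while their derivatives grow linearly. Thus the answer to the question is negative for reducibility and positive for rotations reducibility.
\end{remark}

The linear growth in this example is measured by the degree. Call a smooth $GL(d,\C)$ cocycle \emph{$L^2$-unitary} if $B(\theta+\alpha)A(\theta)B(\theta)^{-1}\in U(d)$ almost everywhere, for some $B$ with $B^{\pm1}\in L^2$. Its \emph{degree} is the almost everywhere limit
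\begin{equation}\label{deg}
D(\theta)=\lim_{n\to\infty}\frac1nA_n(\theta)^{-1}A_n'(\theta),
\end{equation}
where $A_n$ is the $n$-th iterate. For compact groups this invariant was studied by Fr\k{a}czek \cite{Fr}, Krikorian \cite{Kr} and Karaliolios \cite{Ka}; Hou--Pan--Zhou \cite{HPZ} treated analytic $SO(3,\R)$ cocycles at all irrational frequencies. The first half of our proof is the following statement, which involves no parameter.

\begin{theorem}\label{degree}
Let $\alpha\in\R\setminus\Q$ and $A\in C^\infty(\T,GL(d,\C))$. If $(\alpha,A)$ is $L^2$-unitary, then $D$ agrees almost everywhere with a $C^\infty$ function. It is diagonalizable, and its eigenvalues are constants in $\frac{2\pi i}{d!}\Z$.
\end{theorem}

Our method starts from the scheme of \cite{CGYZ}. There, a Fourier truncation of a non-analytic object is treated as a holomorphic function, and width is given up in order to keep it bounded. The compact part of the cocycle stays in the normal form, and the equation for the remaining part is solved only approximately, along a sparse sequence of denominators. We apply the first device to the transfer matrices themselves. Together with a matrix version of the generalized Chambers' formula of \cite{JM,CGYZ}, it shows that a cocycle of degree zero varies slowly at the relevant scales, however resonant its compact part may be. This takes the place of the rotation number.

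Several other ingredients are borrowed. Zooming in at a Lebesgue point and matching almost holomorphic invariant sections across the real axis come from \cite{AK06,AK15}. Holomorphic truncations were used earlier by Klein \cite{Kl}, and the near constancy of the trace by Avila \cite{A10}. Section~\ref{metric} combines the adiabatic expansion of projections \cite{Ne} with the commutation argument of \cite{AFK}. The only deep result that we quote without proof is the domination criterion of Avila--Jitomirskaya--Sadel \cite{AJS}.

\subsection{The spectral applications}
The same proof applies to \eqref{op}.

\begin{theorem}\label{strip}
Let $\alpha\in\R\setminus\Q$ and let $V$ be $C^\infty$. For Lebesgue almost every $E$, either $L(\alpha,S_E^V)>0$, or $(\alpha,S_E^V)$ is $C^\infty$ rotations reducible.
\end{theorem}

The Schr\"odinger conjecture predicts bounded generalized eigenfunctions at almost every energy of the absolutely continuous spectrum. It fails for general ergodic potentials \cite{A15}, and was verified in \cite{AFK,CGYZ} for scalar one-frequency potentials. By \cite{KS}, for almost every $\theta$ the set $\{E:L(\alpha,S_E^V)=0\}$ is an essential support of the absolutely continuous spectrum of multiplicity $2m$ of \eqref{op}. Hence:

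\begin{corollary}
Under the assumptions of Theorem~\ref{strip}, for almost every $E$ in this essential support, all solutions of $H_{V,\alpha,\theta}u=Eu$ are bounded, for every $\theta$.
\end{corollary}

We make no claim about energies where only some of the exponents vanish.

\subsection{The structure of this paper}
Section~\ref{prelim} collects preliminaries and the two facts that require excluding parameters. Section~\ref{typical} describes the iterates near a typical phase. Theorem~\ref{degree} is proved in Section~\ref{split}. Sections~\ref{induct} and~\ref{metric} treat cocycles of degree zero, and Section~\ref{final} completes the proofs of Theorems~\ref{main} and~\ref{strip}.

\section{Definitions and preliminaries}\label{prelim}

\subsection{Cocycles, continued fractions and truncations}
For a $GL(d,\C)$ cocycle put $A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta)$. Its Lyapunov exponents are $L=L_1\ge\dots\ge L_d$, and
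\[
L^k=L_1+\dots+L_k=\inf_n\frac1n\int_\T\ln\|\wedge^kA_n\|\,d\theta.
\]
An \emph{invariant metric} is a positive definite $H(\theta)$ with $A^*H(\cdot+\alpha)A=H$.

Let $p_j/q_j$ be the convergents of $\alpha$. We abbreviate $p=p_j$, $q=q_j$, $\bq=q_{j+1}$, and write $\fr n\in(-\frac12,\frac12]$ for $n\alpha$ modulo $1$. Recall that $1/(2\bq)<|\fr q|<1/\bq$ and $j\le C\ln q$. Every point of $\T$ is within $2/q$ of some $n\alpha$ with $0\le n<q$. The first return times to a half-open interval of length $|\fr{q_{j-1}}|$ lie in $[q,2q]$.

For smooth $A$ and small $y>0$, set $A^y(z)=\sum_{|\nu|\le1/y}\widehat A(\nu)e^{2\pi i\nu z}$. On $|\im z|\le4y$, the functions $(A^y)^{\pm1}$ and each of their derivatives are bounded uniformly in $y$. Moreover,
\begin{equation}\label{trunc}
\|A^y-A\|_{C^r(\T)}=O(y^\infty),\qquad
\sup_{|\im z|\le4y'}\|A^y-A^{y'}\|=O(y^\infty)\quad(y'\le y).
\end{equation}
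Here $O(y^\infty)$ means $O(y^N)$ for every $N$.

\subsection{Matrices}
Let $\rho(Y)$ be the spectral radius of a $d\times d$ matrix $Y$. If $\rho\ge\rho(Y)$, $\rho>0$ and $0\le n\le l$, Schur triangularization gives
\begin{equation}\label{schur}
\|Y^n\|\le\Theta\rho^n,\qquad\Theta=C_d\big(l(1+\|Y\|/\rho)\big)^{d-1}.
\end{equation}
If in addition $\|Y_i-Y\|\le\varepsilon\rho$, expanding the product gives
\begin{equation}\label{prod}
\|Y_n\cdots Y_1-Y^n\|\le\Theta(e^{l\Theta\varepsilon}-1)\rho^n.
\end{equation}
The eigenvalues of $Y$ and $Y'$ can be matched within $C_d(\|Y\|+\|Y'\|)^{1-1/d}\|Y-Y'\|^{1/d}$. Suppose finally that the spectrum of $Y$ is split into two parts at distance $\gamma$. The Riesz projection, and the inverse of $X\mapsto[X,Y]$ on the corresponding off-diagonal matrices, are contour integrals of resolvents. By Cramer's rule, they and their derivatives in $Y$ are bounded by polynomials in $\|Y\|$ and $\gamma^{-1}$.

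\subsection{Dominated splittings}
Fix $0<k<d$. A continuous cocycle $(\beta,X)$, $\beta\in\R$, is \emph{$\Lambda$-dominated} if it has an invariant field of rank $k$ projections $P$ with
\[
\|X_n(\theta)(I-P(\theta))\|\,\|P(\theta)X_n(\theta)^{-1}\|\le\Lambda e^{-n/\Lambda},\qquad n\ge0,\ \theta\in\T.
\]
Such a $P$ is unique and continuous. The determinant of $X|_{\ran P}$ in a continuous trivialization has a winding number $w$, which does not depend on the trivialization. We call $-2\pi w$ the \emph{slope}.

Suppose that $X$ is holomorphic and invertible on an annulus, and let $L^k(s)$ refer to $(\beta,X(\cdot+is))$. This function is convex. Domination is an open condition on $s$. Where it holds, $P$ is holomorphic and $L^k$ is affine, with derivative equal to the slope. The converse is the following.

\begin{theorem}[\cite{AJS}]\label{ajs}
If $\beta$ is irrational, $L^k$ is affine near $s$, and $L_k(s)>L_{k+1}(s)$, then $(\beta,X(\cdot+is))$ is dominated.
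\end{theorem}

We also need the openness of domination with polynomial constants. The proof is in the Appendix.

\begin{lemma}\label{robust}
There is $C_0=C_0(d)$ with the following property. Let $(\beta,X)$ be $\Lambda$-dominated, where $\Lambda\ge C_0$ also bounds $\|X^{\pm1}\|$ and the Lipschitz constant of $X$. If $\|X'-X\|_{C^0}\le\varepsilon\le\Lambda^{-C_0}$, then $(\beta,X')$ is $\Lambda^{C_0}$-dominated with the same slope, and $\|P'-P\|_{C^0}\le\Lambda^{C_0}\varepsilon$. If $P$ is $\Lambda$-Lipschitz, the same holds for $(\beta',X')$ whenever $|\beta'-\beta|\le\varepsilon$.
\end{lemma}

\subsection{Monotone families}
Let $\Omega=iJ$ and $\Omega(v)=v^*\Omega v$. Consider smooth cocycles $A_t:\T\to GL(2m,\C)$ which are entire in $t$ and preserve $\Omega$ for real $t$. The family is \emph{monotone} if for $\eta=\im t>0$
\begin{equation}\label{mono}
A_t^*\Omega A_t\ge\Omega,\qquad A_{t,2}^*\Omega A_{t,2}\ge\Omega+c\eta I,
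\end{equation}
with $c>0$ uniform for bounded $t$. Both of our families are monotone. Indeed, $R_t^*\Omega R_t=\Omega e^{2\eta\Omega}$, and $\Omega(S_E^Vv)=\Omega(v)+2\im E\,|v_1|^2$ for $v=(v_1,v_2)$.

The next lemma belongs to Kotani theory \cite{KS,Xu}. We recall the argument.

\begin{lemma}\label{kotani}
For almost every real $t$ with $L(\alpha,A_t)=0$, the cocycle $(\alpha,A_t)$ is $L^2$-unitary.
\end{lemma}

\begin{proof}
For $\eta>0$, $A_{t,2}$ maps the cone $\Omega\ge0$ into its interior. So the cocycle is dominated, with $k=m$. The dominating bundle is the graph of a contraction $Z(t,\theta)$ between the two eigenspaces of $\Omega$, and $Z$ is holomorphic in $t$. Since $A_{\bar t}^*\Omega A_t=\Omega$, domination also holds for $\eta<0$. Thus the subharmonic function $t\mapsto L^m(\alpha,A_t)$ has its Riesz measure on $\R$. At a real zero $t$ where the local maximal function of this measure is finite, the Riesz representation gives $L^m(\alpha,A_{t+i\eta})=O(\eta)$.

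Let $\mu$ be the minimum of $\Omega$ on the unit vectors of the graph of $Z$. Computing $L^m$ in the metric $\Omega$ on this bundle, we get from \eqref{mono} that $4L^m\ge\int\ln(1+c\eta/\mu)\,d\theta$. For almost every $t$, the limit $Z(t+i0,\theta)$ exists for almost every $\theta$. By Fatou's lemma, its graph is an invariant bundle with $1/\mu\in L^1$. The $\Omega$-orthogonal projection $\Pi$ onto it has norm at most $C/\mu$. Hence $H=\Omega(2\Pi-I)$ is an invariant metric with $H^{\pm1}\in L^1$, and we take $B=H^{1/2}$.
\end{proof}

The following is our only non-resonance condition.

\begin{lemma}\label{sep}
For almost every $(t,\theta)\in\R\times\T$ and all large $j$, the spectrum of $A_{t,q_j}(\theta)$ splits into two parts at distance at least $cj^{-4}$, such that $\Omega\ge0$ on the spectral subspace of the first part and $\Omega\le0$ on that of the second.
\end{lemma}

\begin{proof}
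For $\eta>0$ and $q_j\ge2$, the matrix $M=A_{t,q_j}(\theta)$ satisfies $M^*\Omega M\ge\Omega+c\eta I$. So each eigenvalue obeys $\big||\lambda|^2-1\big|\ge c\eta$. Iterating the inequality shows that $\Omega$ is positive on the expanding spectral subspace and negative on the contracting one. Consider the sum over pairs of eigenvalues
\[
F_j(t,\theta)=\sum_{|\lambda|<1<|\lambda'|}(1-\lambda/\lambda')^{-1/2}.
\]
It is holomorphic for $\eta>0$, and $|F_j(i,\theta)|\le C$. Every term has argument in $(-\frac\pi4,\frac\pi4)$. Hence $\re F_j$ is a positive harmonic function, and $\sqrt2\re F_j$ bounds the modulus of each term. By the Poisson formula and Fatou's lemma,
\[
\iint\liminf_{\eta\to0}\re F_j(t+i\eta,\theta)\,\frac{dt\,d\theta}{1+t^2}\le C.
\]
By the Borel--Cantelli lemma, for almost every $(t,\theta)$ the lower limit is less than $j^2$ for large $j$. Then $|\lambda-\lambda'|\ge\frac12j^{-4}$ for all pairs, along a sequence $\eta\to0$. Along a subsequence the two groups of eigenvalues converge, and so do their Riesz projections.
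\end{proof}

\section{The iterates near a typical phase}\label{typical}

Let $(\alpha,A)$ be smooth and $L^2$-unitary. Put $U=B(\cdot+\alpha)AB^{-1}$ and $\kappa=\|B\|^2+\|B^{-1}\|^2\in L^1$. Apply Birkhoff's theorem to the map $(\theta,u)\mapsto(\theta+\alpha,U(\theta)u)$ of $\T\times U(d)$ and to the function $u^{-1}BA^{-1}A'B^{-1}u$. It shows that the limit \eqref{deg} exists, that $D(\cdot+\alpha)A=AD$, and that
\[
f_l=\|B(A_l^{-1}A_l'-lD)B^{-1}\|\quad\text{satisfies}\quad\int_\T f_l\,d\theta=o(l).
\]
By ergodicity, the unitary conjugacy class of $BDB^{-1}$ is constant. So $D$ has constant spectrum, and $D$ and its spectral projections are bounded by $C\kappa$.

We call a phase \emph{typical} if the following conditions hold. The above identities are valid along its orbit. It is a Lebesgue point of $B$, $B^{-1}$ and $D$. For every rotation $l\alpha$, it satisfies Birkhoff's theorem for $\kappa$, for $f_l$, and for $P(\theta)e^{2\pi i\nu\theta}$, where $\nu\in\Z$ and $P$ is any spectral projection of $D$. Almost every phase is typical. After a translation and a constant conjugation, we assume that
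\[
0\ \text{is typical},\qquad B(0)=I.
\]
Put $D_0=D(0)$ and $\kappa_n=\kappa(n\alpha)$. Then $\sum_{i\le n}\kappa_i=O(n)$ and $\kappa_n=o(n)$.

In the next two lemmas $R,\epsilon>0$ are fixed, and $j\to\infty$. The symbol $\tA$ denotes either $A$ on the real line, or a truncation $A^y$ with $y\le q^{-\epsilon}$ on $|\im z|\le4y$. All estimates are uniform in $0\le n\le2q$.

\begin{lemma}\label{poly}
For $|\im z|\le R/q$ we have $\|\tA_n(z)^{\pm1}\|\le Cq$, and the same holds with $p/q$ in place of $\alpha$. Moreover, $\|A_n^{\pm1}\|_{C^r}\le C_rq^{2r+1}$ and $\|\tA_n-A_n\|_{C^r(\T)}=O(q^{-\infty})$.
\end{lemma}

\begin{proof}
Choose $0\le n_0<q$ with $n_0\alpha$ within $2/q$ of $\re z$. For either frequency, the factors of $\tA_n(z)$ are $A(i\alpha)(I+O(1/q))$, $n_0\le i<n_0+n$. In the frames $B(i\alpha)$ they and their inverses have norm at most $1+C\kappa_i/q$. Therefore $\|\tA_n(z)^{\pm1}\|\le C(\kappa_{n_0}\kappa_{n_0+n})^{1/2}\le Cq$. The other claims follow from the Leibniz rule and telescoping.
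\end{proof}

\begin{lemma}\label{model}
\emph{(i)} For $|z|\le R/q$, $\tA_n(z)=A_n(0)(e^{nzD_0}+o(1))$.

\emph{(ii)} If $D=0$, then $\|(A_n(0)^{-1}\tA_n(z))^{\pm1}\|\le e^{o(1+q|z|)}$ for $|z|\le q^{-2/3}$.

\emph{(iii)} $D_0$ is skew-Hermitian. If $|\fr n|\le R/q$, then $A_n(0)$ is within $o(1)$ of a unitary matrix commuting with $D_0$.
\end{lemma}

\begin{proof}
Fix $l$. For $|z|\le q^{-2/3}$, Taylor's formula gives
\[
A_l(\theta)^{-1}\tA_l(\theta+z)=I+zA_l(\theta)^{-1}A_l'(\theta)+O_l(q^{-4/3}).
\]
Cut the orbit into blocks of length $l$. Then $A_n(0)^{-1}\tA_n(z)$ is a product of matrices $I+zlD_0+e_s$ with
\[
\|e_s\|\le|z|f_l(sl\alpha)+C_lq^{-4/3}\kappa_{sl},
\]
and of one factor $I+o(1+q|z|)$ which comes from the incomplete block. Its inverse has the same form with $-D_0$. By Birkhoff's theorem,
\[
\sum_s\|e_s\|\le\Big(\frac2l\int_\T f_l\,d\theta+o(1)\Big)(1+q|z|).
\]
Since $l$ is arbitrary, (i) and (ii) follow.

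Now let $|\fr n|\le R/q$. For $x\in[-1,1]$ outside a set of measure $o(1)$, the values of $(B,D)$ at $x/q$ and at $x/q+\fr n$ are within $o(1)$ of $(I,D_0)$. For such $x$, the matrix $A_n(x/q)=A_n(0)(e^{nxD_0/q}+o(1))$ is asymptotically unitary and asymptotically commutes with $D_0$. Taking $x=o(1)$ gives the claim on $A_n(0)$. Taking $n=q$ then shows that $e^{xD_0}$ is unitary for all $x\in[-1,1]$.
\end{proof}

\section{Proof of Theorem~\ref{degree}}\label{split}

Let $\mu_1\ge\dots\ge\mu_d$ be the eigenvalues of the Hermitian matrix $iD_0$. Their sum lies in $2\pi\Z$, because $\operatorname{tr}D=\int(\det A)'/\det A$. Fix $k$ with $\mu_k>\mu_{k+1}$; if there is none, the theorem is proved. Let $P(\theta)$ be the spectral projection of $iD(\theta)$ for $\mu_1,\dots,\mu_k$, and let $\sigma=\mu_1+\dots+\mu_k$. We will realize $P$ as the boundary value of dominated splittings.

\subsection{The heights $1/q$}

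\begin{lemma}\label{heightq}
Let $\tA=A^y$ with $1/q\le y\le q^{-\epsilon}$. For large $j$ and $s\in[1/q,2/q]$, the cocycle $(\alpha,\tA(\cdot+is))$ is $q^5$-dominated with slope $\sigma$, and $L^k(s)=\sigma s+o(1/q)$. For each $\nu\in\Z$, its projection $\widetilde P$ satisfies
\begin{equation}\label{bv}
\lim_{j\to\infty}\int_{\im z=1/q}\widetilde P(z)e^{2\pi i\nu z}\,dz=\widehat P(-\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $I\ni0$ be a half-open interval of length $|\fr{q_{j-1}}|$, with return time $\tau(x)\in[q,2q]$. For $z=x+is$, $x\in I$, Lemma~\ref{model} gives
\[
\tA_{\tau(x)}(z)=We^{\tau(x)zD_0}+o(1),
\]
where $W=W(x)$ is unitary and commutes with $D_0$. The main term is bounded together with its inverse, and commutes with the orthogonal projection $P(0)$. Its norm on $\ker P(0)$ is at most $e^{\mu_{k+1}-\mu_k}$ times its conorm on $\ran P(0)$. By the cone criterion, the first return cocycle has an invariant splitting $\widetilde P=P(0)+o(1)$, for which this ratio is at most $e^{-c}$ at each return. The determinant on $\ran\widetilde P$ has modulus $e^{\tau(x)s\sigma+o(1)}$.

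Extend $\widetilde P$ to the whole circle by invariance. By Lemma~\ref{poly}, the domination inequality holds with right side $Cq^4e^{-cn/q}$. Also $L^k(s)=\sigma s+o(1/q)$. So the slope is $\sigma+o(1)$. As it lies in $2\pi\Z$, it equals $\sigma$ for large $j$. In particular, $\sigma\in2\pi\Z$.

For $0\le n<\tau(x)$, Lemma~\ref{model}(i) gives
\[
\widetilde P(z+n\alpha)=A_n(0)(P(0)+o(1))A_n(0)^{-1}=P(n\alpha)+o(\kappa_n).
\]
By Birkhoff's theorem, the integral in \eqref{bv} equals $\int_I\tau(x)(\widehat P(-\nu)+o(1))\,dx$. Finally, $\int_I\tau\,dx=1$.
\end{proof}

\subsection{The intermediate heights}
When $\bq$ is much larger than $q$, we need domination between the heights $1/\bq$ and $1/q$.

\begin{lemma}\label{between}
There are $b,C_1\ge5$, depending only on $d$, such that the following holds for large $j$. If $y=2^{-n}/q\ge\bq^{\,-1/b}$ for an integer $n\ge0$, then $(\alpha,A^y(\cdot+iy))$ is $y^{-C_1}$-dominated with slope $\sigma$.
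\end{lemma}

\begin{proof}
Here $y$ ranges over the numbers in the statement, and $y_*$ is the smallest of them. Note that $q\le1/y\le\bq^{1/b}$. Exponents denoted by $C$ depend only on $d$, and $b$ is chosen last.

Let $X^y$ be the $q$-th iterate of $(p/q,A^y)$, on $|\im z|\le4y$. Put
\[
u_i^y=\frac1q\ln\rho(\wedge^iX^y),\qquad
\phi^y=2u_k^y-u_{k-1}^y-u_{k+1}^y,\qquad
\ell^y(s)=\int_\T u_k^y(x+is)\,dx.
\]
The $u_i^y$ are subharmonic and $1/q$-periodic, and $\ell^y$ is convex. If the eigenvalues of $X^y$ are ordered by decreasing modulus, then $\phi^y=\frac1q\ln|\lambda_k/\lambda_{k+1}|\ge0$. By Lemma~\ref{poly} and the H\"older continuity of eigenvalues, $u_i^y$ is $1/d$-H\"older with constant $y^{-C}$, and
\begin{equation}\label{change}
u_i^y-u_i^{y/2}=O(y^\infty)\quad\text{on }|\im z|\le2y.
\end{equation}

\textbf{1. A lower bound for the derivative of $\ell^y$.}
Let $\tA=A^{y_*}$, $Y=\wedge^kX^{y_*}(z)$ and $l=\lfloor\bq^{\,c_0}\rfloor$. The $l$ factors $\wedge^k\tA_q(z+nq\alpha)$, $0\le n<l$, differ from $Y$ by at most $q^Cl/\bq$. If $c_0=c_0(d)$ is small and $b$ is large, then \eqref{schur} and \eqref{prod} give
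\[
\tfrac12\rho(Y)^l\le\|\wedge^k\tA_{lq}(z)\|\le\bq^{\,C}\rho(Y)^l.
\]
On the real line $\tA_{lq}=A_{lq}+O(\bq^{\,-\infty})$, by Lemma~\ref{poly} at the denominator $\bq$. Also $\int\ln^+\|A_n\|\,d\theta$ is bounded in $n$. So the left inequality gives $\ell^{y_*}(0)\le\bq^{\,-c_0/2}$. By Lemma~\ref{heightq} at the denominator $\bq$ and by convexity, the cocycle $(\alpha,\tA)$ has $L^k(s)\ge\sigma s-1/\bq$ for $|s|\le4y_*$. So the right inequality gives $\ell^{y_*}(s)\ge\sigma s-\bq^{\,-c_0/2}$.

Let $S(y)=8(\ell^y(y/8)-\ell^y(0))/y$. We have shown that $S(y_*)\ge\sigma-16y_*^{c_0b/2-1}$. Convexity and \eqref{change} give $S(y)\ge S(y/2)-O(y^\infty)$. Summing, and using convexity once more, we obtain
\begin{equation}\label{lower}
(\ell^y)'(s)\ge\sigma-y^{c_0b/4},\qquad s>y/8.
\end{equation}

\textbf{2. The gap stays open.}
We prove by induction, starting from $y=1/q$, that
\begin{equation}\label{hyp}
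\phi^y(x+is)\ge y^3\quad\text{and}\quad(\ell^y)'(s)=\sigma\qquad(x\in\T,\ y\le s\le2y).
\end{equation}
For $y=1/q$ and $|z|\le4/q$, we have $X^y(z)=(A^y)_q(z)+O(q^C/\bq)=We^{qzD_0}+o(1)$, with $W$ as above. By periodicity, $\phi^y\ge c/q$ and $\ell^y(s)=\sigma s+o(1/q)$ on the required range. As slopes lie in $2\pi\Z$, this gives \eqref{hyp}.

Assume \eqref{hyp} for some $y>y_*$. By \eqref{lower}, the Riesz mass of $u_k^y$ in the annulus $y/8<\im z<2y$ is at most $y^{c_0b/4}$. Let $v\ge0$ be its Green potential in this annulus, so that $\iint v\le Cy^{c_0b/4}$. The function $\phi^y+2v$ is superharmonic. It is nonnegative on the lower boundary, and at least $y^3$ on the upper one. Hence
\[
\phi^y+2v\ge y^3\,\frac{\im z-y/8}{15y/8}.
\]
Average this over a disc of radius $y^{C}$ whose center has height in $[y/2,y]$. Choose $C$ so that $\phi^y$ oscillates by $o(y^3)$ on the disc. If $b$ is large, the average of $v$ is also $o(y^3)$. We get $\phi^y\ge y^3/6$ at all heights in $[y/2,2y]$. Thus $(p/q,A^y)$ is dominated there, and $(\ell^y)'=\sigma$ there. By \eqref{change} and the discreteness of slopes, \eqref{hyp} holds for $y/2$.

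\textbf{3. Back to $\alpha$.}
By \eqref{hyp}, at height $y$ the spectral projection of $X^y$ for $\lambda_1,\dots,\lambda_k$ has norm and Lipschitz constant at most $y^{-C}$. Apply \eqref{schur} to $X^y$ on its kernel and to $(X^y)^{-1}$ on its range. With Lemma~\ref{poly}, this shows that $(p/q,A^y(\cdot+iy))$ is $y^{-C}$-dominated, with slope $\sigma$. Since $|\alpha-p/q|\le y^b$, Lemma~\ref{robust} finishes the proof.
\end{proof}

\subsection{Decay of the Fourier coefficients}
List the heights $1/q_j$, for large $j$, together with those of Lemma~\ref{between}, as $y_1>y_2>\cdots$. Then $\sum y_n<\infty$ and $y_{n+1}\ge y_n^{2b}$. For each of these heights, let $P^y$ be the projection of $(\alpha,A^y(\cdot+iy))$, and put
\[
c_y(\nu)=\int_{\im z=y}P^y(z)e^{2\pi i\nu z}\,dz,\qquad\nu\ge1.
\]

Let $y'<y$ be consecutive heights. By \eqref{trunc} and Lemma~\ref{robust}, $(\alpha,A^y)$ is also dominated at height $y'$, with slope $\sigma$ and with projection $P^{y'}+O(y'^\infty)$. The convex function $L^k$ of $(\alpha,A^y)$ has the same derivative at $y'$ and at $y$, so it is affine on $[y',y]$. Therefore $L_k-L_{k+1}=2L^k-L^{k-1}-L^{k+1}$ is concave on this interval. It is positive at the endpoints, hence throughout. By Theorem~\ref{ajs}, $P^y$ extends holomorphically to $y'\le\im z\le y$ as the projection of a dominated splitting. Cauchy's theorem now gives, for every $N$,
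\[
\|c_y(\nu)-c_{y'}(\nu)\|\le C_Ny'^{N+1}e^{-2\pi\nu y'}\le C_N'y'\nu^{-N}.
\]
Sum over consecutive heights and use \eqref{bv}. Since $c_{y_1}(\nu)$ decays exponentially, we obtain $\widehat P(-\nu)=O(\nu^{-\infty})$.

Apply the same result to the complex conjugate cocycle, with $d-k$ in place of $k$. The projection is then $I-\overline P$, so $\widehat P(\nu)=O(\nu^{-\infty})$ as well. Thus $P$ is smooth, for every admissible $k$, and so is $D$. Finally, each $\mu_i$ times its multiplicity is a difference of two numbers in $2\pi\Z$. \qed

\section{The inductive step}\label{induct}

In this section $D=0$, and $0$ is a typical phase with $B(0)=I$.

\subsection{Statement and sketch of the proof}
Lemma~\ref{model} says that $A_q$ varies slowly on the scale $1/q$, without a rate. We need a gain of a power of $\bq$ over the step $|\fr q|\approx1/\bq$.

\begin{proposition}\label{gain}
There are $a,c,g_0>0$, depending only on $d$, with the following property. Let $Q$ be a large denominator, and let $q$ be the largest denominator with $q\le Q^3$. Then there is $y$ with
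\[
10^3/q\le y\le g_0/Q,\qquad\bq y\ge\bq^{\,a},
\]
such that for real $|x|\le y/4$:

\emph{(i)} $\|\partial^r(A_n^{\pm1})(x)\|\le C_ry^{-r}$ for all $r$, whenever $0\le n\le q$ and $|\fr n|\le y$;

\emph{(ii)} the eigenvalues of $A_q(x)$ are within $q^{-c}$ of those of $A_q(0)$, and have modulus at most $1+q^{-c}$.
\end{proposition}

The idea is the following. If the transfer matrix is bounded on a complex disc of radius much larger than $1/q$, then its eigenvalues are almost constant there. Its $l$-th power then grows only polynomially on the disc. To restore boundedness it is enough to shrink the disc by a factor $\ln l$ instead of $l$.

Until the end of the section, $\tA=A^{Q^{-1/2}}$ and $q$ is any denominator in $[Q,Q^3]$. We put $M=\tA_q$ and $\delta=\fr q$. The constants $C,c$ depend only on $d$, and $Q$ is large. We will use the commutation relation
\begin{equation}\label{comm}
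M(z+\fr n)\tA_n(z)=\tA_n(z+\delta)M(z).
\end{equation}

\subsection{A Chambers-type estimate}

\begin{lemma}\label{chambers}
Every coefficient $f$ of the characteristic polynomial of $M$ satisfies
\[
|f(x)-f(0)|\le C\min(\bq/q,q)^{-1/2},\qquad x\in[-2/q,2/q].
\]
\end{lemma}

\begin{proof}
Let $R=\frac12\ln\min(\bq/q,q)$, and regard $f$ as a function of $w=z/\fr{q_{j-1}}$. By Lemma~\ref{model}(ii) and (iii), the matrices $M$ and $\tA_{q_{j-1}}^{\pm1}$ are bounded by $2e^{o(R+1)}$ for $|w|\le R+20$. From \eqref{comm} with $n=q_{j-1}$ and Cauchy's estimate we get
\[
|f(w)|\le Ce^R,\qquad|f(w+1)-f(w)|\le Ce^Rq/\bq\qquad(|w|\le R+10).
\]
Let $w_1,w_2\in[-4,4]$ with $|w_1-w_2|\le\frac12$. Integrate $f(w)\big(\cot\pi(w-w_1)-\cot\pi(w-w_2)\big)$ around the rectangle of width $1$ and height $2R+2$ centered at their midpoint. The kernel is $1$-periodic, and is $O(e^{-2\pi|\im w|})$ on the contour. Hence
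\[
|f(w_1)-f(w_2)|\le Ce^R(q/\bq+e^{-2\pi R})\le Ce^{-R}.\qedhere
\]
\end{proof}

\subsection{Main iteration lemma}
Call $y\le Q^{-2/3}$ \emph{admissible for $q$} if
\[
\|\tA_n(z)\|\le2\quad\text{whenever}\quad|z|\le y,\quad0\le n\le q,\quad|\fr n|\le y.
\]
For such $n$, the matrix $\tA_n(x)$ is almost unitary at some real $|x|\le y/2$, because $0$ is a Lebesgue point. Harnack's inequality for $d\ln2-\ln|\det\tA_n|$ then gives
\begin{equation}\label{inv}
\|\tA_n(z)^{-1}\|\le C,\qquad|z|\le y/2.
\end{equation}

\begin{lemma}\label{powers}
There are $c_1\in(0,\frac12)$ and $g_1\ge10^3$, depending only on $d$, such that the following holds. Let $y\ge g_1/q$ be admissible for $q$, put $\Gamma=\min(\bq y,q)$, and let $l$ be an integer with $2\le l\le\Gamma^{c_1}$. Then for $|z|\le y/4$, the eigenvalues of $M(z)$ are within $\Gamma^{-2c_1}$ of those of $M(0)$, and
\[
\rho(M(z))^l\le8,\qquad\|\tA_{sq}(z)\|\le Cl^{d}\quad(0\le s\le l).
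\]
\end{lemma}

\begin{proof}
Let $f$ be as in Lemma~\ref{chambers}. On $[-2/q,2/q]$, Cauchy's estimate gives $|f(x)-f(0)|\le C/(qy)$. Since $\bq y=qy\cdot\bq/q$, this and Lemma~\ref{chambers} give $|f(x)-f(0)|\le C\Gamma^{-1/4}$ there. By \eqref{comm} and \eqref{inv},
\[
|f(x+\fr n)-f(x)|\le C/(\bq y)\qquad(|x|\le2/q,\ 0\le n<q,\ |\fr n|\le y/2).
\]
So the bound $C\Gamma^{-1/4}$ holds on all of $[-y/4,y/4]$. Since $|f|\le C$ on $|z|\le y$, the two constants theorem gives $|f(z)-f(0)|\le C\Gamma^{-c}$ for $|z|\le y/4$. This proves the first claim, if $c_1$ is small and $g_1$ is large.

Let $\rho=\max\big(1,\max_{|z|\le y/4}\rho(M(z))\big)$. The factors $M(z+n\delta)$, $0\le n<l$, differ from $M(z)$ by at most $Cl/\Gamma$. By \eqref{schur} and \eqref{prod},
\begin{equation}\label{close}
\|M(z)^s\|\le Cl^{d-1}\rho^s,\qquad
\|\tA_{sq}(z)-M(z)^s\|\le Cl^{2d}\Gamma^{-1}\rho^s\le\rho^s/4.
\end{equation}
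For real $z$ the same holds with $A_{sq}$ in place of $\tA_{sq}$, since $A_q-M=O(q^{-\infty})$. As $|l\delta|\le y$ and $0$ is a Lebesgue point, there is a real $|x|\le y/4$ with $\|A_{lq}(x)\|\le2$. If $\rho>1$, the first claim gives $\rho(M(x))^l\ge\rho^l/2$. Then $\rho^l/2\le2+\rho^l/4$. Thus $\rho^l\le8$ in all cases, and \eqref{close} gives the last claim.
\end{proof}

\begin{lemma}\label{step}
Under the assumptions of Lemma~\ref{powers}, let $q'=Kq$ be a denominator in $[q,Q^3]$. Then some $y'\le y$ is admissible for $q'$ and satisfies
\[
q'y'\ge c_2\,qy\,\frac{\min(K,l)}{\ln l},\qquad c_2=c_2(d)\in(0,1).
\]
\end{lemma}

\begin{proof}
Put $T=(1+K/l)\ln l$ and $y'=cy/T$, with $c$ small. Fix $0\le n\le q'$ with $|\fr n|\le y'$. We cut the orbit of $0$ of length $n$ into pieces. Starting within $2/q$ of $0$, take $lq$ steps. This moves the point by at most $l/\bq\le y/16$. Then take fewer than $q$ steps to come back within $2/q$ of $0$. Repeat this until fewer than $(l+1)q$ steps remain, and write the remainder as $sq+r$ with $s\le l$ and $0\le r<q$. Each piece shorter than $q$, including the last one, moves the point by at most $y$. So Lemma~\ref{powers} and admissibility give
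\[
u(z):=\ln^+\|\tA_n(z)\|\le CT,\qquad|z|\le y/16.
\]

On the real line, Lemma~\ref{poly} gives
\[
u(x)\le\ln^+\|B(x+\fr n)^{-1}\|+\ln^+\|B(x)\|+o(1).
\]
Hence the mean of $u$ over $[-r,r]$ is $o(1)$ as $Q\to\infty$, uniformly for $y'\le r\le y$. Apply the maximum principle in the two halves of the disc $|z|\le y/16$. For non-real $z$ with $|z|\le2y'$ it gives
\[
u(z)\le\frac1\pi\int_{|x|\le y/16}\frac{|\im z|}{|z-x|^2}\,u(x)\,dx+CT\frac{y'}y.
\]
Average over a disc of radius $y'$ centered at $z_0$, where $|z_0|\le y'$. The averaged kernel is at most $Cy'/(x^2+y'^2)$. By subharmonicity, $u(z_0)\le o(1)+Cc\le\ln2$.
\end{proof}

\subsection{Proof of Proposition~\ref{gain}}
Choose a large integer $K_0$, and then $g_0$ large in terms of $K_0$. By Lemma~\ref{model}, $g_0/Q$ is admissible for $Q$. Let $q_*$ be the largest denominator not exceeding $Q^3$. Suppose that $y$ is admissible for $q$, that $qy\ge g_0$, and that $K_0q\le q_*$. Let $q'=Kq$ be the first denominator with $K\ge K_0$. We claim that some $y'\le y$ is admissible for $q'$, with
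\begin{equation}\label{grow}
q'y'\ge K^{c_1/4}qy.
\end{equation}

\textbf{Case 1:} $K\le K_0^2$. Apply Lemma~\ref{step} with $l=K_0$. The product $qy$ gains the factor $c_2K_0/\ln K_0\ge K^{1/4}$.

\textbf{Case 2:} $K>K_0^2$. First apply Lemma~\ref{step} with $l=2$ to reach the denominator $q''$ which precedes $q'$. We have $q'/q''\ge\sqrt K$ and $q''\ge Q\ge\sqrt K$. So at $q''$ we may take $l=\lfloor K^{c_1/2}\rfloor$. The total gain is at least $c_2^2l/\ln l\ge K^{c_1/4}$.

Iterate \eqref{grow} until $q_*/q<K_0$, and then apply Lemma~\ref{step} with $l=2$. Writing $q$ for $q_*$, we obtain an admissible $y\le g_0/Q$ with $qy\ge g_1(q/Q)^{c_1/4}$. Since $\bq>Q^3$,
\[
\bq y\ge(\bq/Q)^{c_1/4}\ge\bq^{\,c_1/6}.
\]
Take $a=c_1/6$. Cauchy's estimate and \eqref{inv} give (i) for $\tA$. Lemma~\ref{powers}, with $\Gamma\ge q^a$ and $l=\lfloor\Gamma^{c_1}\rfloor$, gives (ii) for $\tA$. By Lemma~\ref{poly}, both pass to $A$. \qed

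\section{Construction of the invariant metric}\label{metric}

\begin{proposition}\label{zero}
Let $(\alpha,A)$ be smooth and $L^2$-unitary, with $D=0$, and let $A$ preserve a nondegenerate Hermitian form $\Omega$. Let $0$ be a typical phase. Suppose that for all large $j$ the spectrum of $A_q(0)$ splits into two parts at distance at least $j^{-5}$. Suppose also that $\Omega\ge-q^{-1/2}$ on the unit vectors of the first spectral subspace, and $\Omega\le q^{-1/2}$ on those of the second. Then $(\alpha,A)$ has a $C^\infty$ invariant metric.
\end{proposition}

We may assume that $\Omega$ is indefinite. Fix a large integer $N$. For a large denominator $Q$, take $q$ and $y$ from Proposition~\ref{gain}. From now on
\[
M=A_q,\qquad\delta=\fr q,\qquad\varepsilon=(\bq y)^{-1}\le\bq^{\,-a}.
\]
We write $F=\cO(\tau)$ if $\|y^r\partial^rF\|\le C_r(\ln q)^{C_r}\tau$ for every $r$, where $C_r$ may depend on $N$ but not on $Q$. Note that $F=\cO(\tau)$ implies $F(\cdot+\delta)-F=\cO(\varepsilon\tau)$.

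By Proposition~\ref{gain}(ii), one fixed contour separates the two parts of the spectrum of $M(x)$ for all $|x|\le y/4$. Let $\Pi_0=\cO(1)$ be the Riesz projection of the first part. The spectrum is invariant under $\lambda\mapsto1/\bar\lambda$, so it lies within $q^{-c}$ of the unit circle. Therefore each part is invariant under this map, and $\Pi_0$ is $\Omega$-selfadjoint. The Hermitian matrix $H_0=\Omega(2\Pi_0-I)$ has $H_0^{\pm1}=\cO(1)$, and by assumption $H_0(0)\ge-(\ln q)^Cq^{-1/2}$. So $H_0(0)$ is positive definite, and by continuity
\begin{equation}\label{pos}
H_0(x)\ge(\ln q)^{-C},\qquad|x|\le y/4.
\end{equation}
The \emph{defect} of a field of projections $\Pi$ is $\Pi(\cdot+\delta)M-M\Pi$. The words diagonal and off-diagonal refer to $\Pi_0$.

\begin{lemma}\label{exist}
On $|x|\le y/8$ there is a field of projections $\Pi=\Pi_0+\cO(\varepsilon)$ whose defect has norm at most $\bq^{\,-N}$.
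\end{lemma}

\begin{proof}
The defect of $\Pi_0$ is $\cO(\varepsilon)$. Suppose that $\Pi=\Pi_0+\cO(\varepsilon)$ has defect $\Delta=\cO(\varepsilon^s)$. We have
\[
\Pi(\cdot+\delta)\Delta\Pi=0,\qquad(I-\Pi(\cdot+\delta))\Delta(I-\Pi)=0.
\]
So the diagonal part of $\Delta$ is $\cO(\varepsilon^{s+1})$. Let $X=\cO(\varepsilon^s)$ be the off-diagonal matrix for which $[M,X]$ is the off-diagonal part of $\Delta$. Put $Y=[X,\Pi_0]$, so that $[Y,\Pi_0]=X$. Then $e^Y\Pi e^{-Y}=\Pi+X+\cO(\varepsilon^{s+1})$ is a projection with defect $\cO(\varepsilon^{s+1})$. A number of steps depending only on $N/a$ suffices. Each step shortens the interval by $|\delta|\le\varepsilon y$.
\end{proof}

\begin{lemma}\label{unique}
Let $\Pi,\Pi'=\cO(1)$ be fields of projections on $|x|\le y/16$. Suppose that both are within $q^{-c}$ of $\Pi_0$, for some fixed $c>0$, and that their defects have norm at most $\tau$. Then for every $r$,
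\[
\|\Pi-\Pi'\|_{C^0}\le(\ln q)^C\tau+C_r(\ln q)^{C_r}\varepsilon^r.
\]
\end{lemma}

\begin{proof}
The difference $X=\Pi-\Pi'$ satisfies $X=\Pi X+X\Pi'$. So its diagonal part is at most $2q^{-c}(\ln q)^C\|X\|_{C^0}$. Subtracting the two defects, at $x$ or at $x-\delta$, gives
\[
\|[M,X]\|_{C^0}\le2\tau+C\varepsilon(\|X\|_{C^0}+\|y\partial X\|_{C^0}).
\]
Inverting the commutator on the off-diagonal part, we get
\[
\|X\|_{C^0}\le(\ln q)^C(\tau+\varepsilon\|y\partial X\|_{C^0}).
\]
The lemma follows from the interpolation inequality $\|y\partial X\|_{C^0}\le C_r(\ln q)^{C_r}\|X\|_{C^0}^{1-1/r}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zero}]
Let $\Pi$ be given by Lemma~\ref{exist}.

\textbf{1. Extension to the circle.}
Let $0\le n\le q$ and $|\fr n|\le y/32$. Put $\Pi'=A_n^{-1}\Pi(\cdot+\fr n)A_n$. By \eqref{comm} for $A$, its defect is at most $C\bq^{\,-N}$, and
\[
A_n^{-1}M(\cdot+\fr n)A_n=M+\cO(\varepsilon).
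\]
Taking Riesz projections in the last identity gives $\Pi'=\Pi_0+\cO(\varepsilon)$. By Lemma~\ref{unique},
\begin{equation}\label{ret}
\|\Pi(x+\fr n)-A_n(x)\Pi(x)A_n(x)^{-1}\|\le\bq^{\,1-N},\qquad|x|\le y/16.
\end{equation}

For $0\le n\le q$, define $\Pi^{[n]}(x+n\alpha)=A_n(x)\Pi(x)A_n(x)^{-1}$ on the arc $I_n=n\alpha+[-y/64,y/64]$. By \eqref{ret} and Lemma~\ref{poly}, any two of these functions differ by $O(\bq^{\,3-N})$ where both are defined. Take a partition of unity $(\chi_n)_{0\le n<q}$ subordinate to the arcs $I_n$, with $\|\chi_n\|_{C^r}\le C_rq^r$, and put $\Pi^\sharp=\sum\chi_n\Pi^{[n]}$. Then
\begin{equation}\label{glue}
\Pi^\sharp-\Pi^{[n]}=O(\bq^{\,3-N})\ \text{ on }I_n,\qquad
\Pi^\sharp(\cdot+\alpha)A-A\Pi^\sharp=O(\bq^{\,3-N})\ \text{ on }\T.
\end{equation}
By Lemma~\ref{poly}, $\|\Pi^\sharp\|_{C^r}=O(q^{e(r)})$, with an exponent $e(r)$ \emph{independent of $N$}.

\textbf{2. Comparison with the next scale.}
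Repeat the construction with $Q_+=\bq$, marking the new objects by $+$. We have $\bq\le q_+\le\bq^{\,3}$ and $y_+\le g_0/\bq\le y/64$. Telescoping \eqref{glue} with the help of Lemma~\ref{poly} gives
\begin{equation}\label{long}
\Pi^\sharp(\cdot+n\alpha)-A_n\Pi^\sharp A_n^{-1}=O(\bq^{\,12-N}),\qquad0\le n\le q_+.
\end{equation}
So on $|x|\le y_+/16$, the old projection $\Pi$ is $\cO(1)$ in the sense of the new scale, and its defect for $M_+$ is $O(\bq^{\,12-N})$.

We check that $\Pi$ is close to $\Pi_{0,+}$. First, $[M_+,\Pi]=O(q_+^{-c})$, and therefore $[\Pi_{0,+},\Pi]=O(q_+^{-c})$, with a smaller $c>0$. For a unit vector $v$, the vector $w=\Pi(I-\Pi_{0,+})v$ lies in $\ran\Pi$, and within $O(q_+^{-c})$ of $\ker\Pi_{0,+}$. By \eqref{pos} at the two scales,
\[
(\ln q)^{-C}|w|^2\le\Omega(w)\le(\ln q)^Cq_+^{-c}.
\]
The same argument bounds $(I-\Pi)\Pi_{0,+}$. Hence $\Pi-\Pi_{0,+}=O(q_+^{-c/3})$.

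Lemma~\ref{unique} now gives $\Pi-\Pi_+=O(\bq^{\,13-N})$ on $|x|\le y_+/16$. Transport this estimate by $A_n$, $0\le n<q_+$, using \eqref{glue}, \eqref{long} and Lemma~\ref{poly}. We obtain
\begin{equation}\label{cauchy}
\|\Pi^\sharp-\Pi^\sharp_+\|_{C^0(\T)}=O(\bq^{\,19-N}).
\end{equation}

\textbf{3. Convergence.}
Fix one sequence of scales $Q,Q_+,\dots$, the same for all $N$. Given $r$, interpolate between \eqref{cauchy} and the $C^{2r}$ bounds. If $N$ is large, then $\|\Pi^\sharp-\Pi^\sharp_+\|_{C^r}=O(1/\bq)$. So $\Pi^\sharp$ converges in $C^r$ to a field of projections $\Pi_\infty$, which is invariant by \eqref{glue}.

Its value $\Pi_\infty(0)=\lim\Pi_0(0)$ does not depend on $N$. By invariance and continuity, neither does $\Pi_\infty$. It is therefore $C^\infty$. The matrix $H=\Omega(2\Pi_\infty-I)$ is invertible and satisfies $A^*H(\cdot+\alpha)A=H$. By \eqref{pos} it is Hermitian and nonnegative at $0$, hence on the orbit of $0$, hence everywhere. Thus $H$ is an invariant metric.
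\end{proof}

\section{Proof of Theorem~\ref{main} and Theorem~\ref{strip}}\label{final}

Let $A_t$ be a monotone family. We show that $(\alpha,A_t)$ has a smooth invariant metric for almost every $t$ with $L(\alpha,A_t)=0$.

Put $h=(2m)!$. It suffices to treat the monotone family $(\alpha/h,A_t(h\,\cdot))$. Indeed, it has the same exponents, and an invariant metric for it can be averaged over the translations by multiples of $1/h$. This replacement multiplies the eigenvalues of the degree by $h$. So by Theorem~\ref{degree} we may assume that they lie in $2\pi i\Z$.

Fix $t$ for which Lemma~\ref{kotani} holds and Lemma~\ref{sep} holds for almost every $\theta$, and write $A=A_t$. By Theorem~\ref{degree}, the eigenspaces $\ker(D(\theta)-2\pi ir)$, $r\in\Z$, are smooth invariant bundles. They are $\Omega$-orthogonal, because $D^*\Omega+\Omega D=0$. Split each of them smoothly and $\Omega$-orthogonally into a positive and a negative subbundle. As complex vector bundles over $\T$ are trivial, we obtain a smooth $\Omega$-orthonormal frame $G$ with
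\[
G(\cdot+\alpha)^{-1}AG=\bigoplus_rA^{(r)}.
\]
Each $A^{(r)}$ preserves a constant nondegenerate Hermitian form, is $L^2$-unitary, and has degree $2\pi ir$. Thus $e^{-2\pi ir\theta}A^{(r)}(\theta)$ has degree zero.

Choose a phase which is typical for $A$ and for all these cocycles, and at which Lemma~\ref{sep} holds. Call it $0$. By Lemma~\ref{model}, $A_q(0)$ is bounded, so
\[
\bigoplus_rA^{(r)}_q(0)=G(0)^{-1}A_q(0)G(0)+O(1/\bq).
\]
The spectrum of the left side therefore splits into two parts at distance at least $j^{-5}$. The corresponding Riesz projection is block diagonal, and is within $j^C/\bq$ of the conjugate by $G(0)$ of the projection in Lemma~\ref{sep}. The factor $e^{-2\pi ir\theta}$ only multiplies $A_q^{(r)}(0)$ by a number of modulus one. Hence Proposition~\ref{zero} applies to each $e^{-2\pi ir\theta}A^{(r)}$. The resulting metrics are also invariant for $A^{(r)}$, and together they give a smooth invariant metric $H$ for $A$.

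It remains to pass to a real symplectic conjugacy. Since $A$ is real, $g=\re H$ is a real invariant metric. The matrix $K=J^{-1}g$ is invertible and skew with respect to $g$, and $K(\cdot+\alpha)A=AK$. So $g_0=g(-K^2)^{-1/2}$ is a smooth real invariant metric with $(J^{-1}g_0)^2=-I$; that is, $g_0$ is symplectic. Then $B=g_0^{1/2}$ belongs to $C^\infty(\T,Sp(2m,\R))$, and $B(\cdot+\alpha)AB^{-1}$ is both symplectic and orthogonal. \qed

\section*{Appendix: Proof of Lemma~\ref{robust}}

The case $n=0$ of the definition gives $\|P\|\le\Lambda$. Represent the $k$-planes near $\ran P(\theta)$ as graphs of maps $Y:\ran P(\theta)\to\ker P(\theta)$. In these charts $X_n$ acts linearly, with norm at most $\Lambda e^{-n/\Lambda}$. This is at most $1/4$ for $n=T=\lceil\Lambda^2\rceil$.

For $n<T$, read the action of $X'(\theta+n\beta')$ in the charts at $\theta+n\beta$ and $\theta+(n+1)\beta$. On the unit ball it differs from the action of $X(\theta+n\beta)$ by at most $\Lambda^C\varepsilon$ in $C^1$. By variation of constants, the actions of $X'_n$ and $X_n$, $n\le T$, differ by at most $\Lambda^C\varepsilon$ in $C^1$ on the ball of radius $1/(2\Lambda)$. If $\beta'\ne\beta$, the change of chart from $\theta+T\beta$ to $\theta+T\beta'$ is equally close to the identity, since $P$ is Lipschitz.

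Thus $X'_T$ maps these balls into one another and contracts them by a factor $1/2$. It has a unique invariant section in them, which lies within $\Lambda^C\varepsilon$ of $\ran P$. By uniqueness, this section is invariant under $X'$. The same argument for the inverse cocycle gives an invariant bundle within $\Lambda^C\varepsilon$ of $\ker P$. These two bundles define $P'$.

Up to a factor $\Lambda^C$, the quantity $\|X_n'(I-P')\|\,\|P'X_n'^{-1}\|$ is the norm of the derivative of the action of $X_n'$ at $\ran P'$. It is therefore at most $\Lambda^C2^{-n/T}$, which is the required domination. Finally, the splitting varies continuously along the segment from $(\beta,X)$ to $(\beta',X')$, so the winding number does not change. \qed

\end{document}
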